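\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb, cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Hom{\operatorname{Hom}}

\begin{document}
\title[Nonexistence of Extremally Disconnected Groups]
{Nonexistence of Nondiscrete\\ Extremally Disconnected Groups\\ of Arbitrary Cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that the existence of a nondiscrete extremally disconnected
topological group implies the existence of a $P$-point ultrafilter or a
measurable cardinal. Hence it is consistent with ZFC that all extremally
disconnected groups are discrete, which solves Arhangel'skii's problem of 1967.
More generally, if there are no $P$-points, then every topological group which is
an $F'$-space is a $P$-space. Under CH, a countable extremally disconnected group
is constructed in which no ultrafilter converging to zero can be mapped to a
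$Q$-point.
\end{abstract}

\maketitle

\section{Preliminaries}

In 1967 Arhangel'skii~\cite{Arh} asked whether ZFC proves the existence of a
nondiscrete Hausdorff extremally disconnected topological group. Such groups exist
under CH~\cite{Sirota}, under $\mathfrak p=\mathfrak c$~\cite{Malykhin}, and
whenever there is a selective ultrafilter~\cite{Louveau} or a measurable
cardinal~\cite{SipMeas}.

The negative results obtained so far concern groups which have a countable
nondiscrete subgroup. Protasov~\cite{Protasov} derived a $P$-point ultrafilter from
a maximal group, and Zelenyuk~\cite{Zelenyuk} derived one from an extremally
disconnected group with a countable nonclosed discrete subset.
Sipacheva~\cite{Sip} obtained a rapid ultrafilter from a countable extremally
disconnected Boolean group having a family of open subgroups whose intersection has
empty interior. Reznichenko and Sipacheva~\cite{RS} then obtained a rapid
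ultrafilter from any countable nondiscrete extremally disconnected group, and so
solved the countable case of the problem. The uncountable case remained open
(see~\cite{SipLin, SipF}). It does not reduce to the study of countable subgroups,
since all of them may be discrete~\cite{Malykhin2}.

In this paper we solve the problem in full. No assumption is made on open
subgroups, discrete subsets, or cardinality, and the ultrafilter that we extract is
a $P$-point instead of a rapid one. The proof needs only a weak form of extremal
disconnectedness. It therefore also answers the question of Sipacheva~\cite{SipF}
on the existence in ZFC of a basically disconnected group, an $F$-group, or an
$F'$-group which is not a $P$-space.

All topological groups are Hausdorff, and $e$ denotes the identity element. A space
is \emph{extremally disconnected} if disjoint open sets in it have disjoint
closures, and it is an \emph{$F'$-space} if this holds for disjoint cozero sets.
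Extremally disconnected spaces, basically disconnected spaces, and $F$-spaces are
all $F'$-spaces. A \emph{$P$-space} is a space in which all $G_\delta$-sets are
open. By a theorem of Isbell (see \cite[12H]{GJ}), an extremally disconnected
Tychonoff $P$-space is discrete unless its cardinality is at least the first
measurable cardinal.

A \emph{seminorm} on a group $G$ is a function $a\colon G\to[0,\infty)$ with
$a(e)=0$, $a(x^{-1})=a(x)$, and $a(xy)\le a(x)+a(y)$. For each neighborhood $U$ of
$e$ in a topological group, there is a continuous seminorm $c$ with
$\{x: c(x)<1\}\subset U$ \cite[Section~3.3]{AT}. Replacing $c$ by $\min\{1,c\}$, we
may assume that $c\le1$.

The image of a filter $\mathcal F$ under a map $f$ to $\omega$ is the filter
$f(\mathcal F)=\{A\subset\omega: f^{-1}(A)\in\mathcal F\}$. A free ultrafilter
$\mathcal U$ on $\omega$ is a \emph{$P$-point} if every map $\omega\to\omega$ is
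constant or finite-to-one on some member of $\mathcal U$. It is a \emph{$Q$-point}
if every finite-to-one map $\omega\to\omega$ is injective on some member of
$\mathcal U$, and it is \emph{selective} if it has both properties. Shelah proved
that if ZFC is consistent, then so is ZFC together with the nonexistence of
$P$-points (see~\cite{Wimmers}).

\section{Statements}

Our main result is the following.

\begin{theorem}\label{t1}
Let $G$ be a topological group which is an $F'$-space but not a $P$-space. Then
there is an open set $Y\subset G$ with $e\in\overline Y\setminus Y$ and a locally
constant map $Y\to\omega$ which takes the filter
$\{V\cap Y: V\text{ is a neighborhood of }e\}$ to a $P$-point ultrafilter. If
$\{e\}$ is a $G_\delta$-set, then $Y$ can be chosen so that $Y\cup\{e\}$ is a
neighborhood of $e$.
\end{theorem}

Together with Isbell's theorem, this gives the first corollary.

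\begin{corollary}\label{c1}
If $G$ is a nondiscrete extremally disconnected topological group, then there
exists a $P$-point ultrafilter or a measurable cardinal $\kappa\le|G|$.
\end{corollary}

\begin{corollary}\label{c2}
If ZFC is consistent, then each of the following statements is independent of ZFC:
\begin{enumerate}
\item every extremally disconnected topological group is discrete;
\item every topological group which is an $F'$-space is a $P$-space.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a model without $P$-points. If it has an inaccessible cardinal, pass to its
$V_\kappa$, where $\kappa$ is the least one. This does not change the ultrafilters
on $\omega$, so we get a model with neither $P$-points nor measurable cardinals.
Both statements hold in it by Theorem~\ref{t1} and Corollary~\ref{c1}. Under CH
both fail, because there is a countable nondiscrete extremally disconnected group
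(see~\cite{Sirota} or Theorem~\ref{t2}).
\end{proof}

Theorem~\ref{t1} is new for countable groups as well. The next corollary, a special
case of it, answers the questions on $P$-points in Problems~4.8 and~4.9
of~\cite{RS}. Combined with~\cite{RS}, it shows that the hypothesis of the theorem
of~\cite{Sip} yields both a rapid ultrafilter and a $P$-point, even without the
open subgroups.

\begin{corollary}\label{c3}
In a countable nondiscrete extremally disconnected group, every free ultrafilter
converging to $e$ can be mapped to a $P$-point.
\end{corollary}

Problem~4.9 of~\cite{RS} also asks whether some ultrafilter converging to $e$ can
be mapped to a selective ultrafilter or to a $Q$-point. Our second theorem shows
that, under CH, the answer is no. In particular, the $P$-point in Theorem~\ref{t1}
cannot be required to be selective.

\begin{theorem}\label{t2}
Under CH, there is a countable extremally disconnected Boolean topological group in
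which exactly one free ultrafilter converges to zero, and no image of this
ultrafilter is a $Q$-point.
\end{theorem}

We do not know whether the group in Theorem~\ref{t1} implies the existence of some
selective ultrafilter unrelated to its neighborhood filter, or whether a $P$-point
alone suffices to construct such a group.

Theorem~\ref{t1} is deduced from three lemmas. The first is standard, and it is the
only place where the $F'$-property is used.

\begin{lemma}\label{l1}
Let $Z$ be a cozero set in an $F'$-space, and let $z\in\overline Z$. Then every
continuous map from $Z$ to a compact metric space has a limit at $z$.
\end{lemma}

\begin{lemma}\label{l2}
Let $\mathcal U$ be a free ultrafilter on $\omega$ no image of which is a
$P$-point. Then there are maps $f,g\colon\omega\to\omega$ such that
$f^{-1}(k)\notin\mathcal U$ for all $k$ and, for each $A\in\mathcal U$, there is a
$k$ for which
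$$
\{l\in\omega: A\cap f^{-1}(k)\cap g^{-1}(l)\text{ is infinite}\}
$$
is infinite.
\end{lemma}

The third lemma is the core of the proof. It holds in any topological group. We fix
$q=100$ and, given a seminorm $a$ on $G$, set
\begin{equation}\label{shells}
X=\{x\in G: a(x)>0\},\qquad S_n=\{x\in G: 0.9<q^na(x)<1.1\}\quad(n\in\omega).
\end{equation}

\begin{lemma}\label{l3}
Let $a\le 1/q$ be a continuous seminorm on a topological group $G$, and let
$f,g\colon\omega\to\omega$. Suppose that, for each $k\in\omega$, there is a
neighborhood $W_k$ of $e$ such that
$W_k\cap X\subset\bigcup\{S_n: f(n)\ne k\}$. Then there is a continuous function
$\varphi\colon X\to\mathbb R$ with the following property.

For any $k\in\omega$ and $\varepsilon>0$, there is a neighborhood $O$ of $e$ such
that, for any $j\in\omega$ and $x\in O\cap S_j$, there is an $N_0\in\omega$ for
which the conditions $N\ge N_0$, $f(N)=k$, and $y\in S_N$ imply $yx\in X$ and
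\begin{align*}
|\varphi(yx)-\varphi(y)-\varphi(x)-1|&<\varepsilon\quad\text{if }g(N)\le j,\\
|\varphi(yx)-\varphi(y)-\varphi(x)|&<\varepsilon\quad\text{if }g(N)\ge N_0.
\end{align*}
\end{lemma}

The idea of obtaining a $P$-point from the parity of a count which is additive up
to a contribution of the junction goes back to the work of Blass and
Hindman~\cite{BH} on union ultrafilters; compare also~\cite{Protasov}. There the
objects counted are gaps in a finite set. In a general group, we have to attach a
finite set to each element, and to do so continuously. For this we use Peetre's
$K$-functional of a pair of seminorms, borrowed from interpolation
theory~\cite{BL}. As a guide, think of $x$ as a subset of $\omega$ with
$a(x)=q^{-\min x}$. The finite set then consists of the points of $x$ at which $f$
attains a new minimum as $x$ is read from left to right.

\section{Proofs}

\begin{proof}[Proof of Lemma~\ref{l1}]
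By compactness, it suffices to show that the map does not have two different
cluster values at $z$. If it did, then the preimages of disjoint open balls about
these values would be disjoint cozero sets in $Z$, and hence in the whole space,
with $z$ in the closure of each.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l2}]
Since $\mathcal U$ is not a $P$-point, some map $g$ is neither constant nor
finite-to-one on any member of $\mathcal U$. The ultrafilter $g(\mathcal U)$ is
free and is not a $P$-point, so some map $h$ is neither constant nor finite-to-one
on any member of $g(\mathcal U)$. Put $f=h\circ g$. Then
$f^{-1}(k)\notin\mathcal U$ for all $k$.

Given $A\in\mathcal U$, let $D=\{l: A\cap g^{-1}(l)\text{ is infinite}\}$. The map
$g$ is finite-to-one on $A\setminus g^{-1}(D)$, so $D\in g(\mathcal U)$. Hence
$D\cap h^{-1}(k)$ is infinite for some $k$, and this $k$ is as required.
\end{proof}

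\begin{proof}[Proof of Lemma~\ref{l3}]
\emph{Step 1: the functions $L_m$.}
Choose continuous seminorms $c_k\le1$ with $\{w: c_k(w)<1\}\subset W_k$, and put
$b=qa+\sum_{k\in\omega}q^{-k}c_k$. This is a continuous seminorm, $qa\le b<3$, and
$b(w)<q^{-k}$ implies $w\in W_k$. For $m\in\omega$ and $z\in G$, we set
$$
L_m(z)=\inf\{a(u)+q^{-m}b(w): z=uw\},\qquad K_m(z)=q^mL_m(z).
$$
The sequence $L_m(z)$ is nonincreasing in $m$, the sequence $K_m(z)$ is
nondecreasing, and
\begin{equation}\label{basic}
L_0(z)=L_1(z)=a(z),\qquad a(z)\le K_m(z)\le b(z)<3.
\end{equation}
If $z=uw$, then $vz=(vu)w$ and $zv=u(wv)$. Therefore,
\begin{equation}\label{lip}
|L_m(vz)-L_m(z)|\le a(v),\qquad |L_m(zv)-L_m(z)|\le q^{-m}b(v).
\end{equation}
We also have
\begin{equation}\label{flat}
0.8\le q^NL_m(y)\le1.1\quad\text{if }y\in S_N,\ f(N)=k,\text{ and }0\le m\le N-k.
\end{equation}
The upper bound follows from $L_m\le a$. For the lower one, let $y=uw$. If
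$b(w)\ge q^{-k}$, then $q^{-m}b(w)\ge q^{-N}$. Otherwise $w\in W_k$, so that either
$a(w)=0$ or $w\in S_n$ with $n\ne N$. In both cases,
$a(u)\ge|a(y)-a(w)|\ge0.8q^{-N}$.

We call $m$ a \emph{jump} of $z$ if $K_{m+1}(z)>2K_m(z)$. By~\eqref{basic}, each
$z\in X$ has only finitely many jumps.

\emph{Step 2: the function $\varphi$.}
Fix a function $\psi\colon\mathbb R\to[0,1]$ with Lipschitz constant $4$ which
equals $1$ on $[1/2,2]$ and $0$ outside $(1/4,4)$. For $z\in X$ and
$n,m\in\omega$, put
$$
s_{n,m}(z)=\min\{\psi(q^nL_m(z)),\,\psi(q^nL_{m+1}(z))\},\qquad
\sigma_n(z)=\sup_m s_{n,m}(z).
$$
If $s_{n,m}(z)>0$, then $K_{m+1}(z)/K_m(z)>q/16$, so $m$ is a jump of $z$.
Moreover, for given $z$ and $m$, there is at most one $n$ with $s_{n,m}(z)>0$.
From~\eqref{basic} we get
\begin{equation}\label{first}
\sigma_N(z)=1\quad\text{and}\quad\sigma_n(z)=0\ \text{ for }n<N\qquad
\text{if }z\in S_N,
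\end{equation}
and from~\eqref{lip} we get
\begin{equation}\label{siglip}
|\sigma_n(vz)-\sigma_n(z)|\le4q^na(v).
\end{equation}
In particular, each $\sigma_n$ is continuous.

Near any $z\in X$, all but finitely many $\sigma_n$ vanish identically. Indeed, let
$\kappa=\lim_mK_m(z)\ge a(z)$, and choose $M$ with $K_M(z)>0.9\kappa$. Suppose that
$b(v)<0.1a(z)$. By~\eqref{lip}, $0.8\kappa<K_m(zv)<1.1\kappa$ for all $m\ge M$, so
$zv$ has no jumps $m\ge M$. For $m<M$, we have
$L_m(zv)\ge q^{-M}a(zv)\ge0.9q^{-M}a(z)$. Hence $\sigma_n(zv)=0$ whenever
$4q^{-n}\le0.9q^{-M}a(z)$.

For a finitely supported sequence $t\in[0,1]^\omega$, we define
$$
\Phi(t)=\sum_{n\in\omega}t_n\cdot\max\{t_i: g(n)\le i<n\},
\quad\text{where }\max\varnothing=0.
$$
Let $\sigma(z)=(\sigma_n(z))_{n\in\omega}$ and $\varphi(z)=\Phi(\sigma(z))$. The
sum is locally finite, so $\varphi$ is continuous on $X$.

\emph{Step 3: the choice of $O$ and $N_0$.}
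Given $k$ and $\varepsilon$, put $R=7k+3$ and choose $\eta>0$ so that
\begin{equation}\label{eta}
q^{k+1}\eta\le0.1\quad\text{and}\quad48(2R+1)q^k\eta<\varepsilon/2.
\end{equation}
Let $O=\{x: b(x)<\eta\}$, and take $x\in O\cap S_j$. Choose $n_0$ so that
$L_m(x)\ge5q^{-n_0}$ for every jump $m$ of $x$. Then $\sigma_n(x)=0$ for
$n\ge n_0$. Choose $N_0>\max\{n_0,k,j\}$ so that
\begin{equation}\label{gamma}
\gamma=5q^{n_0-N_0}\quad\text{satisfies}\quad2(n_0+2R+1)\gamma<\varepsilon/2.
\end{equation}
Let $N\ge N_0$, $f(N)=k$, $y\in S_N$, and $z=yx$. Since $a(y)<a(x)$, we have
$z\in X$.

Consider the sequence $t=\sigma(x)+\sigma(y)$. By~\eqref{first},
$t_n=\sigma_n(x)$ for $n<N$, $t_n=\sigma_n(y)$ for $n\ge N$, and $t_N=1$. We claim
that
\begin{equation}\label{junction}
\Phi(t)=\varphi(x)+\varphi(y)+J,\quad\text{where }J=\max\{\sigma_i(x): i\ge g(N)\}.
\end{equation}
The terms of $\Phi(t)$ with $n<N$ add up to $\varphi(x)$. The term with $n=N$ is
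$J$, while the corresponding term of $\varphi(y)$ is $0$. Each term with $n>N$
equals the corresponding term of $\varphi(y)$: if $g(n)\le N$, then both maxima
equal $1$, and if $g(n)>N$, then they are taken over the same numbers. This
proves~\eqref{junction}.

If $g(N)\le j$, then $J=1$, because $\sigma_j(x)=1$. If $g(N)\ge N_0$, then $J=0$.
So it remains to prove that $|\Phi(\sigma(z))-\Phi(t)|<\varepsilon$.

\emph{Step 4: comparison of $\sigma(z)$ with $t$.} We consider four ranges of $n$.

(a) Let $n<n_0$. Then $|\sigma_n(z)-t_n|\le4q^na(y)\le\gamma$ by~\eqref{siglip}.

(b) Let $n_0\le n<N$. Then $t_n=0$. Suppose that $s_{n,m}(z)>0$ for some $m$. Since
$q^na(y)<0.011$, it follows from~\eqref{lip} that $q^nL_m(x)$ and $q^nL_{m+1}(x)$
lie in $(1/5,5)$. Thus $K_{m+1}(x)/K_m(x)>q/25$, so $m$ is a jump of $x$, and
$L_m(x)<5q^{-n_0}$. This contradicts the choice of $n_0$. Hence $\sigma_n(z)=0$.

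(c) Let $n=N$. By \eqref{lip}, \eqref{flat}, and~\eqref{eta},
\begin{equation}\label{both}
0.7\le q^NL_m(v)\le1.2\quad\text{for }v\in\{y,z\}\text{ and }m\in\{N-k-1,\,N-k\}.
\end{equation}
Hence $\sigma_N(z)=1=t_N$.

(d) Let $n>N$. Suppose that $s_{n,m}(v)>0$ for some $m$ and some $v\in\{y,z\}$.
Then $L_m(v)<4q^{-n}<L_{N-k}(v)$ by~\eqref{both}, so that $m>N-k$ and
$$
0.7q^{-k}\le K_{N-k}(v)\le K_m(v)<4q^{m-n}.
$$
Thus $q^{n-m}<6q^k$, and the second inequality in~\eqref{lip} gives
$$
|s_{n,m}(z)-s_{n,m}(y)|\le4q^{n-m}\eta\le24q^k\eta.
$$
For all other $m$, both $s_{n,m}(z)$ and $s_{n,m}(y)$ vanish. Therefore,
$|\sigma_n(z)-t_n|\le24q^k\eta$. Furthermore, $K_{N-k}(v)\ge0.7q^{-k}$ and
$2^R\cdot0.7q^{-k}>3$, so each $v\in\{y,z\}$ has at most $R$ jumps $m>N-k$. It
follows that there are at most $2R$ indices $n>N$ for which $\sigma_n(z)$ or $t_n$
is nonzero.

The $n$th terms of $\Phi(\sigma(z))$ and $\Phi(t)$ differ by at most
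$2\max_{i\le n}|\sigma_i(z)-t_i|$, and both vanish if $\sigma_n(z)=t_n=0$. Hence
(a)--(d), \eqref{eta}, and~\eqref{gamma} give
$$
|\Phi(\sigma(z))-\Phi(t)|\le2n_0\gamma+2(2R+1)(\gamma+24q^k\eta)<\varepsilon.
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Since $G$ is not a $P$-space, there are neighborhoods $U_k$, $k\in\omega$, of $e$
whose intersection is not a neighborhood of $e$. If $\{e\}$ is a $G_\delta$-set, we
choose them with $\bigcap_kU_k=\{e\}$. Summing suitable seminorms, we obtain a
continuous seminorm $a\le1/q$ with $a^{-1}(0)\subset\bigcap_kU_k$. The set
$X=\{x: a(x)>0\}$ is cozero, and $e\in\overline X\setminus X$. Let $\mathcal F$ be
the trace on $X$ of the neighborhood filter of $e$.

By Lemma~\ref{l1}, the map $\log_qa\bmod1\colon X\to\mathbb R/\mathbb Z$ has a
limit at $e$. Multiplying $a$ by a constant in $(0,1]$, we may assume that this
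limit is $0$. Define the sets $S_n$ by~\eqref{shells}. Then $Y=\bigcup_nS_n$ is a
cozero set belonging to $\mathcal F$. In particular, $Y\cup\{e\}$ is a neighborhood
of $e$ if $\bigcap_kU_k=\{e\}$.

Let $\theta\colon Y\to\omega$ be the locally constant map equal to $n$ on $S_n$.
For each $A\subset\omega$, the characteristic function of $\theta^{-1}(A)$ on $Y$
has a limit at $e$ by Lemma~\ref{l1}. Hence $\mathcal U=\theta(\mathcal F)$ is an
ultrafilter. It is free, because $a$ is continuous at $e$. It suffices to show that
some image of $\mathcal U$ is a $P$-point.

Suppose not, and take $f$ and $g$ from Lemma~\ref{l2}. Since $Y\in\mathcal F$ and
$f^{-1}(k)\notin\mathcal U$ for all $k$, the hypothesis of Lemma~\ref{l3} holds.
Let $\varphi$ be the function given by that lemma, and put $\varepsilon=0.1$. By
Lemma~\ref{l1}, the map $\varphi\bmod2\colon X\to\mathbb R/2\mathbb Z$ has a limit
at $e$. So there is a $\lambda\in\mathbb R$ and a neighborhood $V$ of $e$ such that
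\begin{equation}\label{limit}
\operatorname{dist}(\varphi(z),\lambda+2\mathbb Z)<\varepsilon\quad
\text{for all }z\in VV\cap X.
\end{equation}
The set $A=\theta(V\cap Y)$ belongs to $\mathcal U$. Choose $k$ for which
$$
D=\{l: A\cap f^{-1}(k)\cap g^{-1}(l)\text{ is infinite}\}
$$
is infinite, and let $O$ be the neighborhood given by Lemma~\ref{l3} for $k$ and
$\varepsilon$.

Take $l\in D$. Since $\mathcal U$ is free, there is an $x\in V\cap O\cap S_j$ with
$j\ge l$. Let $N_0$ correspond to this $x$, and take $l'\in D$ with $l'\ge N_0$. By
the definition of $D$, there are $N,N'\in A$ with
$$
N,N'\ge N_0,\qquad f(N)=f(N')=k,\qquad g(N)=l,\qquad g(N')=l'.
$$
Choose $y\in V\cap S_N$ and $y'\in V\cap S_{N'}$. By Lemma~\ref{l3}, the number
$$
\varphi(yx)-\varphi(y)-\varphi(y'x)+\varphi(y')
$$
is within $2\varepsilon$ of $1$. By~\eqref{limit}, it is within $4\varepsilon$ of
an even integer. This is impossible, since $6\varepsilon<1$.
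\end{proof}

We turn to Theorem~\ref{t2}. Its construction follows the pattern of Malykhin's
maximal group~\cite{Malykhin} and uses the Galvin--Glazer method (see~\cite{HS}).
A close precedent is the union ultrafilter of Blass and Hindman~\cite{BH} whose
images under $\min$ and $\max$ are not $Q$-points. Here all images have to be
treated.

Let $B$ be the group of finite subsets of $\omega$ under symmetric difference, with
zero $\mathbf 0=\varnothing$, and let $B_n=\{x\in B: x\cap n=\varnothing\}$. For a
subgroup $E$ of $B$ and $\mu\in\{\min,\max\}$, we write
$E^\times=E\setminus\{\mathbf0\}$ and $\mu E=\{\mu x: x\in E^\times\}$. Vectors
with distinct values of $\mu$ are linearly independent over $\mathbb Z_2$, and $\mu$
takes no new values on their span. A finite $E$ has a basis consisting of such
vectors. Thus every finite subset of $\mu E$ is $\mu E'$ for some subgroup
$E'\subset E$, and two finite subgroups with the same set $\mu E$ are isomorphic by
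a $\mu$-preserving map.

Suppose that partitions $P_\beta$, $\beta<\alpha$, of $\omega$ into finite
intervals are given, where $\alpha<\omega_1$. For finite $I\subset\alpha$ and
$d\ge1$, we define \emph{$(I,d)$-trees} recursively. The $(\varnothing,d)$-trees
are the one-point subsets of $\omega$. If $\beta$ is greater than all elements of
$I$, then an $(I\cup\{\beta\},d)$-tree is a subset of one interval of $P_\beta$
which is the union of $d$ different $(I,d)$-trees, called its \emph{branches}. For
$I\ne\varnothing$, the branches are required to lie in different intervals of
$P_{\max I}$.

An $(I,d)$-tree has $d^{|I|}$ elements. It contains an $(I',d')$-tree whenever
$I'\subset I$ and $d'\le d$. This follows by induction on $|I|$, the case
$|I|\le1$ being clear. Let $\beta'<\beta$ be the two largest elements of $I$. If
$\beta\notin I'$, use one branch. If $\beta,\beta'\in I'$, thin out $d'$ branches.
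If $\beta\in I'$ and $\beta'\notin I'$, take an
$((I'\setminus\{\beta\})\cup\{\beta'\},d')$-tree in one branch.

We call a set $A\subset B$ \emph{$(\alpha,\mu)$-rich} if, for any finite
$I\subset\alpha$, $d\ge1$, and $n\in\omega$, there is a finite subgroup $E$ such
that $E^\times\subset A\cap B_n$ and $\mu E$ is an $(I,d)$-tree. We call $A$
\emph{$\alpha$-rich} if this holds for both $\mu$.

\begin{lemma}\label{l4}
The union of two sets which are not $(\alpha,\mu)$-rich is not
$(\alpha,\mu)$-rich.
\end{lemma}

\begin{proof}
We first prove the following assertion. For any $L,d\ge1$, there is a $D$ such that
if $\mu E$ is the union of consecutive $D$-element sets $M_1<\dots<M_L$ and $c$ is a
$2$-coloring of $E^\times$, then $E$ has a subgroup $W$ for which $\mu W$ meets each
$M_i$ in $d$ points and the color of $x\in W^\times$ depends only on the $i$ with
$\mu x\in M_i$.

By symmetry, we may assume that $\mu=\min$, and we may assume that $E$ is the group
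of all subsets of $\bigcup_iM_i$. For $L=1$, the assertion follows from the finite
unions theorem~\cite{GRS}. Let $s$ and $D'$ be the numbers obtained for $1$ and for
$L$ sets, and consider $L+1$ sets $M_0<M_1<\dots<M_L$ of size $D\ge s$. Fix an
$s$-dimensional group $E_0$ of subsets of $M_0$, and let $E_1$ be the group of all
subsets of $M_1\cup\dots\cup M_L$.

A linear map $T\colon E_0\to E_1$ is a word of length $D$ over the alphabet
$\Hom(E_0,\mathbb Z_2)^L$: its $j$th letter lists the coordinates of $T$ at the
$j$th points of $M_1,\dots,M_L$. Color $T$ by the function $x\mapsto c(x+Tx)$ on
$E_0^\times$. Neither the alphabet nor the number of colors depends on $D$. For
large $D$, the multidimensional Hales--Jewett theorem~\cite{GRS} gives a
monochromatic combinatorial subspace with $D'$ variables. It has the form
$T_0+\Hom(E_0,E_1')$, where $E_1'$ is spanned by $D'$ disjoint nonempty subsets of
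each of $M_1,\dots,M_L$. Thus $c(x+T_0x+y)=c(x+T_0x)$ for all $x\in E_0^\times$ and
$y\in E_1'$. Apply the case of one set to $\{x+T_0x: x\in E_0\}$ and the case of
$L$ sets to $E_1'$. The sum of the two resulting subgroups is the required $W$.

Now let $|I|=r\ge1$, and take $D\ge2d$ which works for $L=(2d)^{r-1}$. Suppose that
$\mu E$ is an $(I,D)$-tree and $E^\times$ is $2$-colored. Keep only $2d$ branches
at each level of the tree except the lowest one, and apply the assertion to the $L$
lowest sets, each of size $D$. Then apply the pigeonhole principle level by level.
We obtain a subgroup $E'$ for which $E'^\times$ is monochromatic and $\mu E'$ is an
$(I,d)$-tree. For $I=\varnothing$, the same conclusion is trivial.

Consequently, if $A_0$ and $A_1$ fail the definition of richness at
$(I_0,d_0,n_0)$ and $(I_1,d_1,n_1)$, respectively, then $A_0\cup A_1$ fails it at
$(I_0\cup I_1,D,\max\{n_0,n_1\})$ for large $D$.
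\end{proof}

Ultrafilters on $B$ are added by the usual rule: $A\in\mathcal U+\mathcal V$ if and
only if $\{x: A+x\in\mathcal V\}\in\mathcal U$. By the Ellis--Numakura lemma, every
nonempty closed subsemigroup of $\beta B$ contains an idempotent~\cite{HS}.

\begin{lemma}\label{l5}
Let $\mathcal H$ be a family of subgroups of $B$ such that $B$ and all finite
intersections of members of $\mathcal H$ are $\alpha$-rich. Then there is an
idempotent ultrafilter containing $\mathcal H$ all of whose members are
$\alpha$-rich.
\end{lemma}

\begin{proof}
Let $\Sigma_\mu$ be the closed set of ultrafilters which contain $\mathcal H$ and
consist of $(\alpha,\mu)$-rich sets. It is nonempty by Lemma~\ref{l4}, and its
elements contain every $B_n$. It suffices to show that
$\Sigma_{\min}+\Sigma_{\max}\subset\Sigma_{\min}\cap\Sigma_{\max}$, since this
intersection is then a nonempty closed subsemigroup.

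Let $\mathcal U\in\Sigma_{\min}$ and $\mathcal V\in\Sigma_{\max}$. Clearly,
$\mathcal H\subset\mathcal U+\mathcal V$. Given $A\in\mathcal U+\mathcal V$ and
$I$, $d$, $n$, choose $E$ such that $\min E$ is an $(I,d)$-tree and
$E^\times\subset B_n\cap\{x: A+x\in\mathcal V\}$. Take $m>\max\bigcup E$, and
choose $E'$ such that $\max E'$ is an $(I,d)$-tree and
$E'^\times\subset B_m\cap\bigcap_{x\in E^\times}(A+x)$. The two groups have the
same dimension, so there is an isomorphism $T\colon E\to E'$. The group
$E''=\{x+Tx: x\in E\}$ satisfies $E''^\times\subset A\cap B_n$, $\min E''=\min E$,
and $\max E''=\max E'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Using CH, list all maps $B\to\omega$ as $h_\alpha$, $\alpha<\omega_1$. We construct
subgroups $H_\alpha\subset B$ and interval partitions $P_\alpha$ such that
\begin{enumerate}
\item[(i)] $H_\alpha$ is $(\alpha+1)$-rich;
\item[(ii)] for each $\beta<\alpha$, there is an $n$ with
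$H_\alpha\cap B_n\subset H_\beta$;
\item[(iii)] either $h_\alpha$ is constant on $H_\alpha^\times$, or there is a
$\mu$ for which the sets $\{h_\alpha(x): x\in H_\alpha^\times,\ \mu x\in J\}$,
$J\in P_\alpha$, are finite and pairwise disjoint.
\end{enumerate}

At stage $\alpha$, conditions (i) and (ii) show that Lemma~\ref{l5} applies to
$\{H_\beta:\beta<\alpha\}$. Let $\mathcal V$ be the resulting idempotent, and write
$h=h_\alpha$. We choose nonzero finite subgroups $E_n$ successively and put
$G_n=E_0+\dots+E_{n-1}$, $G_0=\{\mathbf0\}$, and $H_\alpha=\bigcup_nG_n$. All
members of $\mathcal V$ are $\alpha$-rich, and $\alpha$ is countable. We can
therefore arrange that
\begin{itemize}
\item the sets $\bigcup E_0<\bigcup E_1<\cdots$ are consecutive;
\item each $H_\beta$ with $\beta<\alpha$ contains all but finitely many $E_n$;
\item for any finite $I\subset\alpha$, $d\ge 1$, and $\mu$, infinitely many of the
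sets $\mu E_n$ are $(I,d)$-trees.
\end{itemize}
This ensures (ii). In addition, we may require $E_n^\times$ to lie in any member of
$\mathcal V$ determined by $G_n$. We use this freedom to handle $h$, in the spirit
of Taylor's canonical theorem~\cite{Taylor}.

For $A\subset B$, let $A^*=\{x\in A: A+x\in\mathcal V\}$. Since $\mathcal V$ is
idempotent, $A+x\in\mathcal V$ implies $A^*+x\in\mathcal V$. Let $C$ be the set of
those $x\in B$ for which $y\mapsto h(x+y)$ is constant on a member of $\mathcal V$.
In each of the following cases, the condition imposed on $y\in E_n^\times$ defines
a member of $\mathcal V$, as is seen by induction on $n$.

\emph{Case 1: $\mathbf0\in C$.} Take $j$ with $A=h^{-1}(j)\in\mathcal V$. We
require $x+y\in A^*$ for all $x\in G_n$. Then $h$ is constant on $H_\alpha^\times$.

\emph{Case 2: $\mathbf0\notin C$ and $C\notin\mathcal V$.} Put $A=B\setminus C$. We
require $x+y\in A^*$ and $h(x+y)\notin h(G_n)$ for all $x\in G_n$; note that
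$G_n\cap C=\varnothing$ by induction. Then the sets $h(G_{n+1}\setminus G_n)$ are
finite and pairwise disjoint. In this case, we put $\mu=\max$.

\emph{Case 3: $\mathbf0\notin C$ and $C\in\mathcal V$.} Put
$A=\bigcup_j(h^{-1}(j))^*$. For each $x\in C$, we have $A+x\in\mathcal V$, so
$A\in\mathcal V+\mathcal V=\mathcal V$. We require $y\in A$, $h(y)\notin h(G_n)$,
and $x+y\in(h^{-1}(h(x)))^*$ for all $x\in G_n^\times$; note that
$G_n^\times\subset A$ by induction. Then the value of $h$ at any element of
$H_\alpha^\times$ equals its value at the first nonzero component of this element,
and the sets $h(E_n^\times)$ are finite and pairwise disjoint. In this case, we put
$\mu=\min$.

Now choose the intervals of $P_\alpha$ one after another so that each set
$\bigcup E_n$ lies in a single interval. This gives (iii). Take the intervals so
long that, for any finite $I\subset\alpha$, any $d$, and both $\mu$, infinitely many
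of them contain an $(I\cup\{\alpha\},d)$-tree included in $\mu H_\alpha$. This is
possible because $\mu H_\alpha=\bigcup_n\mu E_n$ contains $(I,d)$-trees arbitrarily
far out. Choosing the corresponding vectors in the groups $E_n$, we obtain (i). The
construction is complete.

The subgroups $H_\alpha\cap B_n$ form a base at zero of a nondiscrete Hausdorff
group topology on $B$. Applying (iii) to two-valued maps, we see that the sets
$(H_\alpha\cap B_n)^\times$ generate an ultrafilter $\mathcal U$. It is the only
free ultrafilter converging to zero. Hence no point lies in the closures of two
disjoint open sets, and the group is extremally disconnected.

Suppose that $h(\mathcal U)$ is a $Q$-point, where $h=h_\alpha$. Then the second
alternative in (iii) holds for some $\mu$. Join different numbers $h(x)$ and $h(y)$
by an edge whenever $x,y\in H_\alpha^\times$ and $\mu x$ and $\mu y$ lie in the same
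interval of $P_{\alpha+1}$. By (iii), this graph on $\omega$ is locally finite. So
$\omega$ can be split into finite intervals in such a way that each edge lies within
two adjacent intervals. The $Q$-point $h(\mathcal U)$ contains a set $A$ which meets
each interval at most once and meets no two adjacent ones. Thus $A$ contains no
edge.

However, $h^{-1}(A)\cap H_\alpha$ contains $(H_\beta\cap B_n)^\times$ for some
$\beta>\alpha$ and $n\in\omega$. By (i), it contains $E^\times$ for some $E$ such
that $\mu E$ is an $(\{\alpha,\alpha+1\},2)$-tree. Take $x,y\in E^\times$ with
$\mu x$ and $\mu y$ in different branches of this tree. These two numbers lie in
different intervals of $P_\alpha$ and in the same interval of $P_{\alpha+1}$. Hence
$h(x)$ and $h(y)$ are different elements of $A$ joined by an edge, which is a
contradiction.
\end{proof}

\end{document}
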